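# A local law at all energies for sparse random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bordenave and Lelarge proved that the resolvent of a sparse random graph is described, at each fixed $z\in\mathbb C_+$, by a recursive distributional equation on a Galton–Watson tree. We show that this description remains valid when $\eta=\operatorname{Im}z$ is polynomially small in the number $n$ of vertices. For the configuration model with any bounded degrees and any bounded potential, the error in the Stieltjes transform is $O(n^{-1/2}\eta^{-2})$, and the spectral measure converges at Wasserstein rate $n^{-1/4}$. Up to logarithms, the same holds for $G(n,d/n)$ for every fixed $d>0$. No energy is excluded, and no regularity of the limit is assumed. We also control the distribution of the diagonal resolvent entries, and deduce polynomial delocalization of most eigenvectors of $G(n,d/n)$ for large fixed $d$.

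## 1. Introduction

### 1.1 Previous results

Let $A$ be the adjacency matrix of a random graph that converges locally to a Galton–Watson tree whose degree law $F_*$ has finite variance. Let $H=A-\alpha\operatorname{diag}(\deg)$, with $\alpha\in\{0,1\}$. Bordenave and Lelarge [BL, Theorem 2] proved that, for fixed $z\in\mathbb C_+$,
$$n^{-1}\operatorname{Tr}(H-z)^{-1}\to\mathbb E X(z)\quad\text{in }L^1,$$
where $X(z)$ is the Green function at the root of the tree. The Erdős–Rényi case goes back to [KSV]. Later work falls into three groups.

* **Qualitative extensions.** The integrability assumptions needed for convergence of the spectral measure were removed, and the convergence was upgraded to the Kolmogorov distance [BLS, ATV, B]. These results give no polynomial rate.
* **Logarithmic scales.** Comparing balls in the graph with balls in the tree resolves the spectrum at scale about $1/\log n$; see for instance [Ge]. Balls of radius $O(\log n)$ cannot give more. A union of $k$-cycles looks like $\mathbb Z$ up to radius about $k/2$, but its spectral measure has at most $k$ atoms.
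* **Polynomial scales.** Local laws are known for Erdős–Rényi graphs whose mean degree tends to infinity [EKYY, HKM, ADK, HK]. At fixed degree they are known for regular graphs [BHY, HY], and for regular graphs with a weak random potential, inside the unperturbed bulk [OA]. See also [HX] for random lifts. This literature reaches much finer scales than we do, but the limiting object is deterministic or a small perturbation of a deterministic one.

To my knowledge, no local law at any scale $\eta=n^{-c}$, and no polynomial rate for the spectral measure, was known for supercritical $G(n,d/n)$ with fixed $d$ or for general bounded degree sequences. We prove both.

### 1.2 Results

Fix integers $d_1,\dots,d_n\ge0$ with even sum $M$, and real numbers $V_1,\dots,V_n$. Give vertex $v$ exactly $d_v$ half-edges, and pair all half-edges uniformly at random. Let $A$ be the adjacency matrix of this configuration model, with loops counted twice. Put
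$$H=A+\operatorname{diag}(V),\qquad G(z)=(H-z)^{-1},\qquad m_n(z)=n^{-1}\operatorname{Tr}G(z),$$
and let $\mu_n$ be the empirical spectral measure of $H$.

The associated tree is defined as follows. The root has a uniform type $v\in[n]$ and $d_v$ children. Every other vertex independently has type $w$ with probability $d_w/M$, and then has $d_w-1$ children. A vertex of type $v$ carries the potential $V_v$. Let $X(z)$ be the Green function at the root, let $\mu$ be the expected spectral measure at the root, and put $m(z)=\mathbb EX(z)$. With $v,w$ distributed as above,
$$X\overset d=\Big(V_v-z-\sum_{i=1}^{d_v}Y_i\Big)^{-1},\qquad Y\overset d=\Big(V_w-z-\sum_{i=1}^{d_w-1}Y_i\Big)^{-1},$$
where the $Y_i$ are independent copies of $Y$. For $V_v=-\alpha d_v$ these are the equations of [BL].

Throughout, $z=E+i\eta$, $W_1$ is the Wasserstein distance, $C$ denotes absolute constants, and
$$K_0=1+\max_v d_v+\max_v|V_v|,\qquad K=K_0+|z|.$$

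**Theorem 1 (local law and rate).** For all $n$, all degrees and potentials, all $E\in\mathbb R$ and $0<\eta\le1$,
$$\mathbb E|m_n(z)-m(z)|\le\frac{CK^2}{\sqrt n\,\eta^2},\qquad\qquad \mathbb E\,W_1(\mu_n,\mu)\le\frac{CK_0^3}{n^{1/4}}.$$
Moreover, for $t>0$,
$$\mathbb P\Big(|m_n(z)-m(z)|\ge\frac{CK^2}{\sqrt n\,\eta^2}+\frac t{\sqrt n\,\eta}\Big)\le4e^{-t^2/(CK)}.$$

A *test function* is a $C^2$ map $\varphi:\mathbb C\to\mathbb R$ whose gradient and Hessian have norm at most $1$.

**Theorem 2 (diagonal entries).** In the same setting, for every test function $\varphi$,
$$\mathbb E\Big|\frac1n\sum_v\varphi(G_{vv}(z))-\mathbb E\varphi(X(z))\Big|\le\frac{CK^3}{n^{1/5}\eta^2}.$$

The next result covers the three families of examples in [BL]: regular graphs, graphs with given degrees, and Erdős–Rényi graphs.

**Corollary 3.** Let $H=A-\alpha\operatorname{diag}(\deg)$ with $\alpha\in\{0,1\}$. Let $X_*,m_*,\mu_*$ refer to the Galton–Watson tree with a degree law $F_*$ of finite variance.

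(a) Consider the configuration model with empirical degree law $F_n$. For an integer $\Lambda\ge1$ put
$$\delta=W_1(F_n,F_*)+\sum_k(k-\Lambda)_+F_*(k)+\frac1n.$$
Then, for $|z|\le\Lambda$, $0<\eta\le1$ and every test function $\varphi$,
$$\mathbb E|m_n-m_*|\le C\Big(\frac{\Lambda^2}{\sqrt n\,\eta^2}+\frac\delta\eta\Big),\qquad \mathbb EW_1(\mu_n,\mu_*)\le C\Big(\frac{\Lambda^3}{n^{1/4}}+\delta\Big),$$
$$\mathbb E\Big|\frac1n\sum_v\varphi(G_{vv})-\mathbb E\varphi(X_*)\Big|\le C\Big(\frac{\Lambda^3}{n^{1/5}\eta^2}+\frac\delta\eta\Big).$$

(b) Consider $G(n,d/n)$ with fixed $d>0$, and $F_*=\operatorname{Poi}(d)$. For $|z|\le\log n$ and $0<\eta\le1$, the same three expectations are at most
$$\frac{C_d\log^2n}{\sqrt n\,\eta^2},\qquad\frac{C_d\log^3n}{n^{1/4}},\qquad\frac{C_d\log^3n}{n^{1/5}\eta^2},$$
respectively.

If $M\to\infty$ and $\sum d_v^2=O(M)$, the configuration model is simple with probability bounded below [J]. The bounds then also hold for the uniform simple graph with these degrees, with larger constants.

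Let $a_d$ be the expected mass of the absolutely continuous part of the adjacency spectral measure at the root of the $\operatorname{Poi}(d)$ tree. Arras and Bordenave [AB, Theorem 1] proved that $a_d\to1$ as $d\to\infty$.

**Corollary 4 (eigenvectors).** Fix $d>0$ and $0<\kappa<1/10$. For any orthonormal eigenbasis $(u_j)$ of the adjacency matrix of $G(n,d/n)$,
$$\frac1n\sum_{j,v}|u_j(v)|^2\,\mathbf 1\{|u_j(v)|^2\le n^{-\kappa}\}\ge a_d-o_{\mathbb P}(1).$$
In particular, let $\varepsilon>0$ and $d\ge d_0(\varepsilon)$. With probability tending to one, all but $\varepsilon n$ of the $u_j$ put mass at most $2\varepsilon$ on every set of at most $\varepsilon n^\kappa$ vertices.

**Sharpness.** For fixed $z$, the order $n^{-1/2}$ in Theorem 1 is optimal. Take all $d_v=1$, with $V_v=0$ on half of the vertices and $V_v=1$ on the other half. Then $nm_n(z)$ is an affine function of the number of edges between the halves, and its slope is a nonzero rational function of $z$. That number fluctuates on the scale $\sqrt n$. We do not claim that the powers of $\eta$, or the exponents $1/4$, $1/5$ and $1/10$, are optimal.

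### 1.3 Method and standard tools

We never analyse the stability of the recursive equation. Instead we compare two independent copies of the graph with one graph of twice the size, and iterate.

The comparison is an interpolation in the style of Guerra–Toninelli [GT] and Bayati–Gamarnik–Tetali [BGT]. As in Salez's version for prescribed degrees [S], some half-edges stay unmatched. In those works the interpolation error has a sign. Here it has no sign, and we show instead that it is small, because the two copies are exchangeable and their empirical statistics concentrate.

To obtain estimates polynomial in $\eta$, we make the unmatched half-edges absorbing and use their scattering matrix, as in the theory of quantum graphs [KS]. Measuring Green functions in the hyperbolic metric, as in Section 5, is familiar from [FHS].

We use three standard facts.

**(F1) Qualitative convergence.** Repeat the list $(d_v,V_v)_{v\le n}$ $N$ times. As $N\to\infty$, the configuration model converges locally to the tree of §1.2. The expected spectral measure then converges weakly to $\mu$, and $G_{oo}(z)\to X(z)$ in law for a uniform vertex $o$. The same holds, with limits $\mu_*$ and $X_*$, when $V_v=-\alpha d_v$ and the degree laws converge in $W_1$ to a law $F_*$ of finite variance. See [BL, BLS, B]. The essential self-adjointness needed in the second case is [BLS, Proposition 7]; see also [AB, §2].

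**(F2) Poincaré inequality.** The random transposition walk on $M$ points has spectral gap $2/M$ [DS]. By tensorization, a Hilbert-valued function $Y$ of independent uniform permutations of disjoint $M$-element sets satisfies
$$\mathbb E\|Y-\mathbb EY\|^2\le\frac1{4M}\sum_{x,y}\mathbb E\|Y-Y^{xy}\|^2.$$
The sum is over ordered pairs in the same set, and $Y^{xy}$ is the value after composing with the transposition $(x\,y)$.

**(F3) Concentration** [W, Theorem 2.19]. If a real function $f$ of a uniform perfect matching of $M$ points changes by at most $c$ under a switching of two pairs, then
$$\mathbb P(|f-\mathbb Ef|\ge t)\le2e^{-t^2/(Mc^2)}.$$

## 2. Partial matchings and their scattering matrix

In the estimates of Sections 2–6 we allow $0<\eta\le2$, and we put
$$h=\eta/K^2.$$
For a half-edge $a$, let $e_a$ be the coordinate vector of its vertex. We write $G_{va}=e_v^TGe_a$, and similarly $G_{ab}$.

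Let $\omega$ be a partial matching, and let $O=O(\omega)$ be its set of unmatched, or *open*, half-edges. Let $B$ be the matrix with columns $(e_a)_{a\in O}$. Define
$$L=\operatorname{diag}(V)-z+\sum_{\{a,b\}\in\omega}(e_ae_b^T+e_be_a^T)-iBB^T,\qquad G=L^{-1}.$$
The matrix $L$ is complex symmetric and $\operatorname{Im}L\le-\eta$. Hence $G$ exists, is symmetric, and $\|G\|\le1/\eta$. For a perfect matching, $L=H-z$.

We can also write
$$L=\operatorname{diag}(V)-z+\sum_{a,b}(U_\omega)_{ab}\,e_ae_b^T,\tag{1}$$
where $U_\omega$ is a unitary matrix indexed by all half-edges. It has a block $J=\begin{pmatrix}0&1\\1&0\end{pmatrix}$ for each matched pair, and a diagonal entry $-i$ for each open half-edge. In particular $\|L\|\le K$.

Define the scattering matrix and some associated quantities by
$$S=iI-2B^TGB,\qquad r_a=S_{aa},\qquad h_a=1-|r_a|^2,\qquad D_{ab}=1-r_ar_b.$$

**Lemma 5.** The matrix $S$ is a symmetric contraction. For $a\in O$,
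$$\sum_{b\in O\setminus\{a\}}|S_{ab}|^2\le h_a,\qquad\sum_v|G_{va}|^2\le\frac{h_a}{4\eta},\qquad\|GB\|^2\le\frac1{4\eta},\qquad h_a\ge h.\tag{2}$$
Moreover,
$$|1-r_aw|\ge\frac{h_a}2\quad(|w|\le1),\qquad\qquad\sum_{b\in O\setminus\{a\}}\frac{|S_{ab}|^2}{|D_{ab}|^2}\le\frac4h.\tag{3}$$

*Proof.* The resolvent identity gives $\operatorname{Im}G=G^*(\eta+BB^T)G$. With $g=B^TGB$,
$$S^*S=I-4\operatorname{Im}g+4g^*g=I-4\eta\,(GB)^*(GB).$$
This identity and its diagonal entries give $\|S\|\le1$ and the first three bounds in (2). The fourth follows from the second, since $\|Ge_a\|\ge1/\|L\|$. Finally $|1-r_aw|\ge1-|r_a|\ge h_a/2$, which together with (2) gives (3). ∎

For distinct $a,b\in O$, let $\omega+ab$ be the matching with the pair $\{a,b\}$ added. For a function $f$ of matchings, write $\partial_{ab}f=f(\omega+ab)-f(\omega)$.

**Lemma 6 (adding an edge).** Let primes refer to $\omega+ab$. Put $s=S_{ab}$, and let $S_{[ab]}$ be the $2\times2$ block of $S$ on $\{a,b\}$. Then
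$$\frac{\det L'}{\det L}=\tfrac12\det(I-JS_{[ab]})=\tfrac12\big((1-s)^2-r_ar_b\big),\tag{4}$$
$$G'_{vv}-G_{vv}=-2\,\frac{r_bG_{va}^2+2(1-s)G_{va}G_{vb}+r_aG_{vb}^2}{(1-s)^2-r_ar_b},\tag{5}$$
$$\sum_v|G'_{vv}-G_{vv}|\le\frac4\eta,\qquad\sum_{c\in O'}|r'_c-r_c|\le4.\tag{6}$$

*Proof.* Let $B_0=(e_a\ e_b)$. Then $L'=L+B_0(J+iI)B_0^T$. We have $\det(J+iI)=-2$ and
$$(J+iI)^{-1}+B_0^TGB_0=\tfrac12(J-iI)+\tfrac12(iI-S_{[ab]})=\tfrac12(J-S_{[ab]}).$$
The matrix determinant lemma gives (4). The Woodbury formula gives $G'=G-2GB_0(J-S_{[ab]})^{-1}B_0^TG$, and hence (5). Both formulas remain valid if $a$ and $b$ lie at the same vertex.

For any square matrix, the sum of the moduli of the diagonal entries is at most the rank times the operator norm. Apply this to $G'-G$, and to the difference between $S'$ and the restriction of $S$ to $O'$. Both have rank at most $2$, which gives (6). ∎

## 3. The doubling lemma

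The *doubled system* consists of two copies, called sides $+$ and $-$, of the vertices, potentials and half-edges. It has the same $K$ and the same tree as the original system. An edge is *crossing* if it joins the two sides, and *internal* otherwise. Let $O_\pm$ be the sets of open half-edges on the two sides.

For even $q,k\ge0$ with $q+k\le M$, let $\Omega(q,k)$ be the set of partial matchings with $|O_+|=|O_-|=q$ and exactly $k$ crossing edges. The side-preserving permutations of half-edges act transitively on $\Omega(q,k)$. So any random element of $\Omega(q,k)$ whose law is invariant under these permutations is uniform.

Fix an even $q\ge4$. Call $\omega$ *admissible* if $q-2\le|O_\pm|\le q$. For sides $\sigma,\tau$, let $\partial_{\sigma\tau}f(\omega)$ be the average of $\partial_{ab}f$ over $a\in O_\sigma$, $b\in O_\tau$, $a\ne b$.

**Lemma 7.** Let $f$ be a real function on partial matchings of the original and doubled systems. Assume that $|\partial_{ab}f|\le\ell$, and that $f$ is the sum of its values on the two sides when there are no crossing edges. Suppose there are functions $T_{\sigma\tau}$ on admissible matchings such that, for every $k$:

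* **(H1)** $|\partial_{\sigma\tau}f(\omega)-T_{\sigma\tau}(\omega)|\le\epsilon$ for admissible $\omega$;
* **(H2)** $|T_{\sigma\tau}(\omega+ab)-T_{\sigma\tau}(\omega)|\le\epsilon$ for $\omega\in\Omega(q,k)$ and distinct open $a,b$;
* **(H3)** $\mathbb E|T_{++}+T_{--}-2T_{+-}|\le\epsilon$ for $\omega$ uniform in $\Omega(q,k)$.

Let $\bar f_n$ and $\bar f_{2n}$ be the means of $f$ over perfect matchings of the original and doubled systems. Then
$$|\bar f_{2n}-2\bar f_n|\le2q\ell+4M\epsilon.$$

*Proof.* Let $u(q,k)$ be the mean of $f$ on $\Omega(q,k)$. Then $u(0,0)=2\bar f_n$. Since $M$ is even, $\bar f_{2n}$ is a convex combination of the numbers $u(0,k)$ with $k$ even. If $q>M$, all these numbers lie within $M\ell$ of $f(\emptyset)$, and we are done.

Assume $q\le M$, and let $\omega$ be uniform in $\Omega(q,k)$. Adding a uniform $++$ edge and then a uniform $--$ edge gives a uniform element of $\Omega(q-2,k)$. Adding two uniform crossing edges gives a uniform element of $\Omega(q-2,k+2)$. If $\omega'$ and $\omega''$ are the respective intermediate matchings, then
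$$u(q-2,k)-u(q-2,k+2)=\mathbb E\big[\partial_{++}f(\omega)+\partial_{--}f(\omega')-\partial_{+-}f(\omega)-\partial_{+-}f(\omega'')\big].$$
Using (H1) four times, (H2) twice and (H3) once, this is at most $7\epsilon$ in modulus. Hence
$$|u(q-2,k)-u(q-2,0)|\le4M\epsilon\qquad\text{for all even }k\le M-q+2.$$

Now take a uniform element of $\Omega(0,k)$, and put $k'=\min(k,M-q+2)$. If $k'=k$, delete $(q-2)/2$ uniformly chosen internal edges on each side. Otherwise delete all internal edges and $k-k'$ uniformly chosen crossing edges. In both cases we delete $q-2$ edges and obtain a uniform element of $\Omega(q-2,k')$. Thus $|u(0,k)-u(q-2,k')|\le q\ell$.

Applying this to $k$ and to $0$ gives $|u(0,k)-u(0,0)|\le2q\ell+4M\epsilon$. ∎

## 4. The two sides have the same statistics

**Lemma 8.** Let $\theta\in\{0,1\}$. Let $\Phi$ map the open unit disc into a Hilbert space, with $\Phi(0)=0$ and
$$\|\Phi(r)-\Phi(r')\|\le\frac{|r-r'|}{\big((1-|r|^2)(1-|r'|^2)\big)^{\theta/2}}.\tag{7}$$
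Let $Z_\sigma$ be the average of $\Phi(r_a)$ over $a\in O_\sigma$. For $\omega$ uniform in $\Omega(q,k)$,
$$\mathbb E\|Z_+-Z_-\|^2\le\frac{CK}{q\,\eta\,h^\theta}.$$

*Proof.* Put $Y=q(Z_+-Z_-)$. Exchanging the sides preserves the law of $\omega$ and changes the sign of $Y$, so $\mathbb EY=0$. The matching $\omega$ is the image of a fixed matching under independent uniform permutations of the two sides, so (F2) applies.

Fix half-edges $x,y$ on the same side, and let primes refer to the image of $\omega$ under $(x\,y)$. Let $\omega(x)$ denote the partner of $x$, with $\omega(x)=x$ if $x$ is open. The set $\Gamma=\{x,y,\omega(x),\omega(y)\}$ is the same for $\omega$ and $\omega'$. The matrix $U_{\omega'}-U_\omega$ is supported on $\Gamma\times\Gamma$ and has norm at most $2$.

Put $g_a^2=\sum_{u\in\Gamma}|G_{au}|^2$. By (1) and $G-G'=G(L'-L)G'$,
$$|r_a-r_a'|\le4g_ag_a'\qquad(a\in O\cap O').$$
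The restrictions of $S$ and $S'$ to $O\cap O'$ are contractions whose difference has rank at most $4$. Hence $\sum_{a\in O\cap O'}|r_a-r_a'|\le8$. By Cauchy–Schwarz,
$$\Big(\sum_{a\in O\cap O'}\frac{|r_a-r_a'|}{(h_ah_a')^{\theta/2}}\Big)^2\le8\sum_{a\in O\cap O'}\frac{4g_ag_a'}{(h_ah_a')^\theta}\le16\sum_{a\in O}\frac{g_a^2}{h_a^{2\theta}}+16\sum_{a\in O'}\frac{g_a'^2}{h_a'^{2\theta}}.$$
The last two sums have the same expectation, because $\omega'$ is also uniform.

The sets $O$ and $O'$ differ only if exactly one of $x,y$ is open. In that case each has one extra element, which contributes a vector of norm at most $h^{-\theta/2}$, by (7) with $r'=0$. Therefore
$$\mathbb E\|Y-Y'\|^2\le64\,\mathbb E\sum_{a\in O}\frac{g_a^2}{h_a^{2\theta}}+\frac8{h^\theta}\,\mathbb P(O\ne O').$$

Now sum over $(x,y)$. For fixed $\omega$, at most $4qM$ pairs have $O\ne O'$. Also, for $a\in O$, the bounds (2) give
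$$\sum_{x,y}g_a^2\le4M\sum_vd_v|G_{va}|^2\le\frac{MKh_a}\eta.$$
Since $h_a^{1-2\theta}\le h^{-\theta}$ and $|O|=2q$, (F2) yields $\mathbb E\|Y\|^2\le CKq/(\eta h^\theta)$. ∎

## 5. Proof of Theorem 1

We apply Lemma 7 to
$$\Theta(\omega)=\operatorname{Im}\operatorname{Tr}\log L,$$
the sum of the arguments, in $(-\pi,0)$, of the eigenvalues of $L$. All logarithms are principal. The function $\Theta$ is additive over the two sides. For a perfect matching, $\Theta=n\int\arg(\lambda-z)\,d\mu_n(\lambda)$.

### Step 1: the effect of one edge

We claim that
$$\partial_{ab}\Theta=\operatorname{Im}\operatorname{Tr}\log(I-JS_{[ab]}),\qquad\text{and hence}\qquad|\partial_{ab}\Theta|\le\pi.\tag{8}$$
For every $z\in\mathbb C_+$, the matrix $JS_{[ab]}$ is a contraction, and $I-JS_{[ab]}$ is invertible by (4). So the eigenvalues of $I-JS_{[ab]}$ have positive real part. Both sides of the identity in (8) are therefore continuous in $z\in\mathbb C_+$, and by (4) they agree modulo $2\pi$. As $z\to i\infty$, the left side tends to $0$ and the right side tends to $\arg(1-i)+\arg(1+i)=0$. This proves (8).

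Next, with $s=S_{ab}$ and $D=D_{ab}$,
$$\Big|\partial_{ab}\Theta-\operatorname{Im}\log D+2\operatorname{Im}\frac sD\Big|\le C\frac{|s|^2}{|D|^2}.\tag{9}$$
If $|s|>|D|/6$, this follows from $|\partial_{ab}\Theta|\le\pi$ and $|\arg D|\le\pi/2$.

Otherwise, multiply the off-diagonal entries of $S_{[ab]}$ by $t\in[0,1]$. The resulting matrix $S_t$ is a convex combination of contractions, and
$$\det(I-JS_t)=D(1+w_t),\qquad w_t=\frac{-2ts+t^2s^2}D,\qquad|w_t|\le\frac12.$$
By continuity from $t=0$, we have $\operatorname{Tr}\log(I-JS_1)=\log D+\log(1+w_1)$. Expanding the last logarithm and using $|D|\le2$ gives (9).

### Step 2: the hypotheses of Lemma 7

Define $\Phi(r)=(r^j/\sqrt j)_{j\ge1}\in\ell^2$. Then
$$\|\Phi(r)-\Phi(r')\|^2=\log\frac{|1-r\overline{r'}|^2}{(1-|r|^2)(1-|r'|^2)}=\log\Big(1+\frac{|r-r'|^2}{(1-|r|^2)(1-|r'|^2)}\Big),$$
so (7) holds with $\theta=1$. With the bilinear product $x\cdot y=\sum_jx_jy_j$, we have $\log(1-rr')=-\Phi(r)\cdot\Phi(r')$. Set
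$$T_{\sigma\tau}=\frac1{|O_\sigma||O_\tau|}\sum_{a\in O_\sigma,\,b\in O_\tau}\operatorname{Im}\log D_{ab}=-\operatorname{Im}(Z_\sigma\cdot Z_\tau).$$

*(H1).* Average (9) over $a\ne b$. By (3), the right side has average at most $C/(qh)$. For the linear term, $\|S\|\le1$ gives
$$\Big|\sum_{a\in O_\sigma,\,b\in O_\tau}\frac{S_{ab}}{1-r_ar_b}\Big|\le\sum_{j\ge0}\Big|\sum_{a\in O_\sigma,\,b\in O_\tau}r_a^jS_{ab}r_b^j\Big|\le\sum_{j\ge0}\sum_{a\in O}|r_a|^{2j}=\sum_{a\in O}\frac1{h_a}\le\frac{2q}h.$$
The terms $a=b$ of this sum total at most $2q/h$ in modulus. Including the terms $a=b$ in the average of the bounded quantity $\operatorname{Im}\log D_{ab}$ changes it by $O(1/q)$. So the error in (H1) is at most $C/(qh)$.

*(H2).* We have $\|\Phi(r_a)\|\le h^{-1/2}$. Adding an edge removes at most two terms from each average $Z_\sigma$. By (6) and (7), it moves the other terms by at most $4/h$ in total. So $Z_\sigma$ changes by at most $C/(qh)$, and $T_{\sigma\tau}$ changes by at most $C/(qh^{3/2})$.

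*(H3).* We have
$$T_{++}+T_{--}-2T_{+-}=-\operatorname{Im}\big[(Z_+-Z_-)\cdot(Z_+-Z_-)\big].$$
By Lemma 8, its expected modulus is at most $CK/(q\eta h)$.

Thus Lemma 7 applies with $\ell=\pi$ and $\epsilon=CK^3/(q\eta^2)$.

### Step 3: iteration

Let $q$ be the least even integer with $q\ge8K^2\sqrt n/\eta$. Since $M\le Kn$, Lemma 7 gives
$$\Big|\frac{\bar\Theta_{2n}}{2n}-\frac{\bar\Theta_n}n\Big|\le\frac{CK^2}{\sqrt n\,\eta}.$$
Apply this to the system repeated $2^j$ times, for each $j\ge0$, and sum the geometric series. By (F1), $\bar\Theta_{2^jn}/(2^jn)$ tends to $\int\arg(\lambda-z)\,d\mu$. Hence
$$\Big|\int\arg(\lambda-z)\,d(\mathbb E\mu_n-\mu)(\lambda)\Big|\le\frac{CK^2}{\sqrt n\,\eta}\qquad(0<\eta\le2).\tag{10}$$

### Step 4: the Stieltjes transform

The integral in (10) is the imaginary part of a holomorphic function whose derivative is $m-\mathbb Em_n$. For $\eta\le1$, the gradient estimate for harmonic functions on the disc of radius $\eta/2$ around $z$ gives
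$$|\mathbb Em_n(z)-m(z)|\le\frac{CK^2}{\sqrt n\,\eta^2}.$$
A switching deletes two edges and adds two. By (6) it changes $\operatorname{Tr}G$ by at most $16/\eta$. Applying (F3) to the real and imaginary parts gives the tail bound of Theorem 1. Integrating that bound gives the bound on $\mathbb E|m_n-m|$.

### Step 5: the Wasserstein distance

Let $N(t)=(\mu_n-\mu)((-\infty,t])$. This function vanishes outside $[-K_0,K_0]$, and $W_1(\mu_n,\mu)=\|N\|_{L^1}$.

Let $P_\eta(t)=\eta/(\pi(t^2+\eta^2))$. Then
$$(P_\eta*N)(E)=-\frac1\pi\int\arg(\lambda-z)\,d(\mu_n-\mu)(\lambda).$$
By (10), (8) and (F3), $\mathbb E|(P_\eta*N)(E)|\le CK_0^2/(\sqrt n\,\eta)$ for $|E|\le K_0$ and $\eta\le2$.

The kernel
$$Q_\eta(t)=2P_\eta(t)-P_{2\eta}(t)=\frac{6\eta^3}{\pi(t^2+\eta^2)(t^2+4\eta^2)}$$
is a probability density with first absolute moment $O(\eta)$. Since $N$ has total variation at most $2$, we get $\|N-Q_\eta*N\|_{L^1}\le C\eta$. Therefore, for $\eta\le1$,
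$$\mathbb EW_1(\mu_n,\mu)\le C\eta+\int_{-K_0}^{K_0}\mathbb E|(Q_\eta*N)(E)|\,dE\le C\eta+\frac{CK_0^3}{\sqrt n\,\eta}.$$
Take $\eta=n^{-1/4}$. ∎

## 6. Proof of Theorem 2

We apply Lemma 7 to $f(\omega)=\sum_v\varphi(G_{vv})$. This function is additive, and by (6) we may take $\ell=4/\eta$. Assume $q\eta\ge1$. We shall verify (H1)–(H3) with
$$\epsilon=CK^{9/4}\eta^{-2}(q\eta)^{-1/4}.\tag{11}$$

For $a\in O$ put $p_a(v)=|G_{va}|/\sqrt{h_a}$. By (2),
$$\sum_vp_a(v)^2\le\frac1{4\eta},\qquad\sum_{a\in O}p_a(v)^2\le\frac1{4\eta h}.\tag{12}$$
For $|w|\le1$ define
$$\xi_{av}(w)=\frac{-2wG_{va}^2}{1-r_aw},\qquad\Psi_a(w)=\sum_v\big[\varphi(G_{vv}+\xi_{av}(w))-\varphi(G_{vv})\big].$$
By (3), $|\xi_{av}|\le4p_a(v)^2$ and $|d\xi_{av}/dw|\le8p_a(v)^2/h$. Hence
$$|\Psi_a|\le\frac1\eta,\qquad\operatorname{Lip}(\Psi_a)\le\frac2{\eta h}.\tag{13}$$
Let $\Psi_\sigma$ be the average of $\Psi_a$ over $a\in O_\sigma$, and let $\nu_\sigma$ be the empirical law of $(r_a)_{a\in O_\sigma}$. Set
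$$T_{\sigma\tau}=\int\Psi_\sigma\,d\nu_\tau+\int\Psi_\tau\,d\nu_\sigma.$$

### Verification of (H1)

Fix distinct open $a,b$, and write $s=S_{ab}$, $D=D_{ab}$ and
$$\alpha_v=\xi_{av}(r_b),\qquad\beta_v=\xi_{bv}(r_a),\qquad\gamma_v=-\frac{4G_{va}G_{vb}}D.$$
Since $|D|\ge\max(h_a,h_b)/2$, we have $|\gamma_v|\le8p_a(v)p_b(v)$. The sum $\alpha_v+\beta_v+\gamma_v$ is the right side of (5) with $s$ replaced by $0$. We claim that
$$\sum_v|G'_{vv}-G_{vv}-\alpha_v-\beta_v-\gamma_v|\le\frac{C|s|}{\eta|D|}.\tag{14}$$
If $|s|\le|D|/6$, the denominator in (5) differs from $D$ by at most $3|s|\le|D|/2$. The $v$-th term is then at most
$$C\frac{|s|}{|D|^2}\big(|G_{va}|^2+|G_{vb}|^2\big)\le C\frac{|s|}{|D|}\big(p_a(v)^2+p_b(v)^2\big),$$
and (12) applies. If $|s|>|D|/6$, the left side of (14) is at most $C/\eta$ by (6) and (12). This proves (14).

The bound on the Hessian of $\varphi$ gives
$$\varphi(x+\alpha+\beta+\gamma)-\varphi(x+\alpha)-\varphi(x+\beta)+\varphi(x)=\nabla\varphi(x)\cdot\gamma+O\big(|\alpha||\beta|+|\gamma|(|\alpha|+|\beta|+|\gamma|)\big).$$
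Write $\nabla\varphi(G_{vv})\cdot\gamma=\operatorname{Re}(c_v\gamma)$ with $|c_v|\le1$, and put $\Xi=(GB)^T\operatorname{diag}(c)\,GB$. The matrix $\Xi$ does not depend on $a,b$, and $\|\Xi\|\le1/(4\eta)$. Also $\sum_vc_v\gamma_v=-4\Xi_{ab}/D$. Using $2p_a^2p_b^2\le p_a^3p_b+p_ap_b^3$, we obtain
$$|\partial_{ab}f-\Psi_a(r_b)-\Psi_b(r_a)|\le\frac{C|S_{ab}|}{\eta|D_{ab}|}+\frac{C|\Xi_{ab}|}h+C\sum_v\big(p_a(v)^3p_b(v)+p_a(v)p_b(v)^3\big).$$

By Cauchy–Schwarz, (3) and (12),
$$\sum_{b\ne a}\frac{|S_{ab}|}{|D_{ab}|}\le C\sqrt{\frac qh},\qquad\sum_b|\Xi_{ab}|\le\frac{C\sqrt q}\eta,\qquad\sum_bp_b(v)\le C\sqrt{\frac q{\eta h}},\qquad\sum_vp_a(v)^3\le\eta^{-3/2}.$$
So the error, averaged over pairs, is at most
$$\frac C{\sqrt q}\Big(\frac1{\eta\sqrt h}+\frac1{\eta h}+\frac1{\eta^2\sqrt h}\Big)\le CK^2\eta^{-2}(q\eta)^{-1/2}.$$
By (13), including the terms $a=b$ in the average of $\Psi_a(r_b)+\Psi_b(r_a)$ costs at most $C/(q\eta)$. This proves (H1) with the value (11).

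### Verification of (H2)

Let primes refer to the matching with one more edge. By (13), removing at most two indices from the averages changes $T_{\sigma\tau}$ by at most $C/(q\eta)$. By (6) and (13), replacing the evaluation points $r_b$ by $r'_b$ changes it by at most $C/(q\eta h)$.

It remains to compare $\Psi_a$ and $\Psi_a'$ for $a\in O'$. For $|w|\le1$,
$$|\Psi_a(w)-\Psi_a'(w)|\le\sum_v\big(|\xi_{av}(w)-\xi'_{av}(w)|+|\xi_{av}(w)|\,|G_{vv}-G'_{vv}|\big).$$
By (3), this gives
$$\|\Psi_a-\Psi'_a\|_\infty\le\sum_v\Big(\frac4h|G_{va}^2-G_{va}'^2|+\frac8hp_a(v)^2|r_a-r_a'|+4p_a(v)^2|G_{vv}-G'_{vv}|\Big).$$
Sum over $a\in O'$. By (6) and (12), the last two terms contribute at most $C/(\eta^2h)$.

For the first term, note that $GB'$ and $G'B'$ have at most $2q$ columns and norm at most $(4\eta)^{-1/2}$. Their difference has rank at most $2$. Thus
$$\sum_{a\in O',\,v}|G_{va}^2-G_{va}'^2|\le\|(G-G')B'\|_{\rm HS}\,\|(G+G')B'\|_{\rm HS}\le\frac{2\sqrt q}\eta.$$
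Altogether $T_{\sigma\tau}$ changes by at most $C/(\sqrt q\,\eta h)+C/(q\eta^2h)$. This proves (H2) with the value (11).

### Verification of (H3)

By (13),
$$|T_{++}+T_{--}-2T_{+-}|=2\Big|\int(\Psi_+-\Psi_-)\,d(\nu_+-\nu_-)\Big|\le\frac8{\eta h}W_1(\nu_+,\nu_-).$$
It therefore suffices to show that $\mathbb EW_1(\nu_+,\nu_-)\le C(K/(q\eta))^{1/4}$. This is trivial if $q\eta\le K$, so assume $q\eta>K$.

Let $\psi$ be $1$-Lipschitz on the closed unit disc, with $\psi(0)=0$. Extend it to a $C$-Lipschitz function on the torus $[-\pi,\pi]^2$. Convolve it with the product Jackson kernel of degree at most $R$, which is a nonnegative trigonometric polynomial of mass one with first absolute moment $O(1/R)$. The result is a trigonometric polynomial $\sum_{|j|_\infty\le R}\hat\psi_je^{ij\cdot r}$, uniformly within $C/R$ of $\psi$. It is $C$-Lipschitz, so $\sum|j|^2|\hat\psi_j|^2\le C$.

For $j\in\mathbb Z^2\setminus\{0\}$, put $\Phi_j(r)=(e^{ij\cdot r}-1)/|j|$. Cauchy–Schwarz and the supremum over $\psi$ give
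$$W_1(\nu_+,\nu_-)\le\frac CR+C\Big(\sum_{0<|j|_\infty\le R}\Big|\int\Phi_j\,d(\nu_+-\nu_-)\Big|^2\Big)^{1/2}.$$
Each $\Phi_j$ satisfies the hypothesis of Lemma 8 with $\theta=0$. Hence
$$\mathbb EW_1(\nu_+,\nu_-)\le\frac CR+CR\Big(\frac K{q\eta}\Big)^{1/2}.$$
Taking $R=\lceil(q\eta/K)^{1/4}\rceil$ proves (H3).

### Conclusion

Let $q$ be the least even integer with $q\ge8Kn^{4/5}/\eta$. Lemma 7 and (11) give
$$|\bar f_{2n}-2\bar f_n|\le CK^3n^{4/5}\eta^{-2}.$$
Summing over repeated doublings as in Step 3 of Section 5, and using (F1),
$$\big|\bar f_n/n-\mathbb E\varphi(X(z))\big|\le CK^3n^{-1/5}\eta^{-2}.$$
Finally, (F3) gives $\mathbb E|f-\bar f_n|\le C\sqrt{Kn}/\eta$. ∎

## 7. Proof of Corollary 3

**A coupling.** Let $(d_v)$ and $(d'_v)$ be degree sequences with even sums $M\ge M'$, and put $\rho=n^{-1}\sum_v|d_v-d'_v|$. The first set of half-edges can be turned into the second by at most $n\rho$ operations of two kinds:

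* move a specified half-edge to another vertex;
* delete two specified half-edges and, unless they were matched to each other, match their partners.

Each operation preserves uniformity of the matching and affects at most three edges. So the two models can be coupled with the rank and the trace norm of $H-H'$ both at most $Cn\rho$. The rank bound used for (6), and Lidskii's inequality, give
$$\frac1n\sum_v|G_{vv}-G'_{vv}|\le\frac{C\rho}\eta,\qquad W_1(\mu_n,\mu_n')\le C\rho.\tag{15}$$

Let $F,F'$ be degree laws of finite variance. Apply (15) to longer and longer sequences whose joint empirical law converges in $W_1$ to an optimal coupling of $F$ and $F'$. By (F1), and by convexity and lower semicontinuity of $W_1$, the corresponding trees satisfy
$$|\mathbb E\varphi(X_F)-\mathbb E\varphi(X_{F'})|\le\frac{CW_1(F,F')}\eta,\qquad W_1(\mu_F,\mu_{F'})\le CW_1(F,F')\tag{16}$$
for every test function $\varphi$. This includes $\varphi=\operatorname{Re}$ and $\varphi=\operatorname{Im}$.

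**Part (a).** Put $d_v'=\min(d_v,\Lambda)$. If the sum is odd, lower one positive degree by one. Since $k\mapsto(k-\Lambda)_+$ is $1$-Lipschitz, we have $\rho\le\delta$ and $W_1(F_n',F_*)\le2\delta$. Apply Theorems 1 and 2 to $(d'_v)$, for which $K\le4\Lambda$. Then use (15) for the graphs and (16) for the trees.

**Part (b).** Form a multigraph with $N\sim\operatorname{Poi}(dn/2)$ edges whose $2N$ endpoints are independent and uniform. Given its degrees, it is a configuration model. Its edge multiplicities are independent $\operatorname{Poi}(d/n)$ variables, and it has $d/2$ loops on average. It can therefore be coupled with $G(n,d/n)$ so that the expected number of differing edges is $O_d(1)$. As in (15), these edges contribute $O_d(1/(n\eta))$ to the resolvent errors and $O_d(1/n)$ to the Wasserstein error.

If we use $N'\sim\operatorname{Poi}(dn)$ endpoints from the same sequence instead of $2N$, the vertex counts become independent $\operatorname{Poi}(d)$ variables. Hence
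$$\mathbb EW_1(F_n,\operatorname{Poi}(d))\le\frac{\mathbb E|2N-N'|}n+\sum_{k\ge0}\sqrt{\frac{\mathbb P(\operatorname{Poi}(d)>k)}n}\le\frac{C_d}{\sqrt n}.$$
With $\Lambda=\lceil\log n\rceil$ we get $\mathbb E\delta\le C_d/\sqrt n$. Apply part (a) conditionally on the degrees. ∎

**Remark (Anderson model at any disorder).** Suppose the degrees are all equal and the $V_v$ are independent with a compactly supported law $\nu$. Then Theorems 1 and 2 also hold for the tree with independent $\nu$-distributed potentials, with $K_0$ computed from the support of $\nu$. Indeed, changing potentials changes $G$ by at most $\eta^{-2}\sum_v|V_v-V'_v|$ in trace norm. As in (16), replacing the empirical law $\nu_n$ by $\nu$ on the tree then costs $CW_1(\nu_n,\nu)/\eta^2$ for resolvents and $CW_1(\nu_n,\nu)$ for spectral measures. Finally, $\mathbb EW_1(\nu_n,\nu)\le K_0/\sqrt n$.

## 8. Proof of Corollary 4

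Choose $\kappa<\kappa'<1/10$ and put $\eta=n^{-\kappa'}$. Fix $R\ge1$. Let $\chi:\mathbb C\to[0,1]$ be smooth, equal to $1$ on $\{|w|\le R\}$ and to $0$ on $\{|w|\ge2R\}$. The function $\varphi(w)=\chi(w)\operatorname{Im}w$ is a constant multiple of a test function. On $\mathbb C_+$ it satisfies $0\le\varphi(w)\le\min(\operatorname{Im}w,2R)$.

Fix $v$, write $t_j=|u_j(v)|^2$, and let $\lambda_j$ be the eigenvalues. By subadditivity of $\min(\cdot,2R)$,
$$\int_{-R}^R\varphi(G_{vv}(E+i\eta))\,dE\le\sum_j\int_{\mathbb R}\min\Big(\frac{t_j\eta}{(E-\lambda_j)^2+\eta^2},\,2R\Big)dE.$$
The $j$-th integral is at most $\pi t_j$. It is also at most
$$\int_{\mathbb R}\min(t_j\eta/x^2,\,2R)\,dx=4\sqrt{2R\eta t_j}.$$
Use the first bound when $t_j\le n^{-\kappa}$. Otherwise use the second, with $\sqrt{t_j}\le t_jn^{\kappa/2}$. Since $\sum_jt_j=1$,
$$\int_{-R}^R\varphi(G_{vv}(E+i\eta))\,dE\le\pi\sum_jt_j\mathbf 1\{t_j\le n^{-\kappa}\}+4\sqrt{2R\,n^{\kappa-\kappa'}}.$$

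Average over $v$. Since $2\kappa'<1/5$, Corollary 3(b) shows that the averaged left side equals
$$\int_{-R}^R\mathbb E\varphi(X_*(E+i\eta))\,dE+o_{\mathbb P}(1).$$
For almost every tree, the boundary value $X_*(E+i0)$ exists and is finite for almost every $E$. Moreover $\pi^{-1}\operatorname{Im}X_*(E+i0)$ is the density of the absolutely continuous part of the spectral measure at the root. By Fatou's lemma, the lower limit of the last integral is at least
$$\mathbb E\int_{-R}^R\operatorname{Im}X_*(E+i0)\,\mathbf 1\{|X_*(E+i0)|\le R\}\,dE.$$
This increases to $\pi a_d$ as $R\to\infty$, which proves the first assertion.

For the second, take $d$ so large that $a_d>1-\varepsilon^2$. By Markov's inequality, with probability tending to one, all but $\varepsilon n$ eigenvectors have mass at most $\varepsilon$ on the coordinates with $|u_j(v)|^2>n^{-\kappa}$. The remaining coordinates contribute at most $\varepsilon$ to any set of at most $\varepsilon n^\kappa$ vertices. ∎
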